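# Level lines of the three-dimensional Ising interface and Brownian polymers under geometric area tilts

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the low temperature Ising model in a three-dimensional box of side $L$ which is periodic in one horizontal direction, has minus spins on the floor, and has plus spins on its other faces. The minus phase forms a film whose thickness is of order $\log L$, and each layer of the film ends in a level line near a side of the box. We prove that, for $L$ outside a set of small logarithmic density, the top level lines converge under $(L^{2/3},L^{1/3})$ scaling to the infinite ensemble of non-colliding Brownian lines with geometric area tilts. The ratio of consecutive tilts is $e^{m}$, where $m$ is the inverse correlation length of the bulk.

## 1. Ising level lines and geometric area tilts.

### 1.1. Introduction.

Caputo, Ioffe and Wachtel [5] introduced an ensemble of ordered Brownian paths above a wall, in which the $j$-th path pays $\lambda^{j-1}$ times the area below it. They proposed to derive it as a scaling limit of the level lines of a discrete interface. Their guiding example was the Solid-On-Solid (SOS) surface, which is a simplified version of the interface between the two phases of the three-dimensional Ising model.

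In this paper we derive the ensemble from the Ising model itself. No area tilt is put in by hand. The tilts come from the interaction of the interface with the floor, and we show that they are asymptotically geometric. The interface has overhangs and is surrounded by bubbles, so its level lines have no Markov property. There are logarithmically many of them, and they interact.

### 1.2. Level lines above a hard wall.

For the SOS model, the limit shape of the level lines and fluctuations of size $L^{1/3+o(1)}$ were obtained in [7]. A lower bound of order $L^{1/3}$ was proved in [3]. The closest earlier work is that of Chen, Hegde, Kim and Serio [9], who prove the matching upper bound for SOS and describe the scaling limit as the subject of ongoing work.

Convergence to the area-tilted ensemble is known for a random walk model [15]. Ferrari–Spohn limits are known when only one line matters at a time, as in critical prewetting for the planar Ising model [17] and for the Discrete Gaussian surface [10].

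For the three-dimensional Ising interface above a floor, the published results concern its height. Gheissari and Lubetzky [14] treated the interface conditioned to stay above a plane. Chen, Gheissari and Lubetzky [8] proved that a hard floor lifts it to a logarithmic height.

### 1.3. The limiting ensemble.

Fix $\lambda>1$. Random continuous functions $X_1>X_2>\dots>0$ on $\mathbb R$ have the *Brownian Gibbs property* if the following holds for all $n$ and all $u<v$. Given everything else, $X_1,\dots,X_n$ on $[u,v]$ are independent standard Brownian bridges, weighted by
$$\exp\Big(-\sum_{j\le n}\lambda^{j-1}\int_u^vX_j\Big)$$
and conditioned on $X_1>\dots>X_{n+1}$.

We use the following theorem of Caputo and Ganguly [4, Theorem 3.7]. *There is exactly one law $\mu_\lambda$ with this property such that $X_1(s)$ is tight uniformly in $s$, and $\sup_{|s|\le T}X_j(s)\to0$ in probability as $j\to\infty$, for every $T$.* This is the ensemble constructed in [5, 6].

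### 1.4. The model and the result.

Write sites as $(t,y,z)$. A *layer* is a set $\{z=\text{const}\}$, a *column* is a set $\{(t,y)=\text{const}\}$, and a *row* consists of the columns with a given $t$.

Put $x=e^{-2\beta}$. Let $\mathbb P$ be the Ising measure on $\mathbb Z_L\times\{1,\dots,L\}^2$, in which every edge with unequal spins has weight $x$. The boundary condition is minus on the floor $z=0$, and plus on $z=L+1$, $y=0$ and $y=L+1$. The level line of layer $z$ is
$$\gamma_z(t)=\max\{y:\ (t,y,z)\text{ is joined to }\{y=0\}\text{ by plus spins in layer }z,\text{ within }\{y\le L/2\}\}.$$
It is extended to real $t$ by linear interpolation.

Let $\chi(h)=\sum_{u\in\text{layer }h+1}\operatorname{Cov}(\sigma_0,\sigma_u)$ in the minus phase on $\mathbb Z^3$. Set
$$m=-\lim_{h\to\infty}h^{-1}\log\chi(h),\qquad\lambda=e^m=e^{8\beta}(1+O(x)).$$
Two further positive constants depend only on $\beta$: the amplitude $A$ of the repulsion from the floor (Appendix B), and the diffusivity $\mathsf v$ of a step (Appendix C). Define
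$$a_z=A\lambda^{-z},\qquad \ell_z=(\mathsf v/a_z)^{1/3},\qquad B_z=\ell_z^2/\mathsf v,\qquad k=\max\{z:\ La_z>1\}.$$
Thus $a_z\ell_zB_z=1$ and $k=m^{-1}\log L+O(1)$. Moreover $\ell_k\asymp L^{1/3}$ and $B_k\asymp L^{2/3}$.

**Theorem 1.1.** *Let $\beta$ be large, and let $L\to\infty$ through sizes with $La_k\ge\beta^2$. Then:*

1. *With probability tending to one, all connected sets of minus spins in the layers $z>k$ have diameter at most $\lceil\log^2L\rceil$.*
2. *The lines*
$$X_j^L(s)=\ell_k^{-1}\gamma_{k+1-j}(B_ks),\qquad j=1,2,\dots,$$
*converge jointly in law to $\mu_\lambda$, uniformly on compact sets.*

**Remark 1.** One always has $La_k\in(1,\lambda]$, so the excluded sizes have logarithmic density $O(\beta^{-1}\log\beta)$. They surround the sizes at which a new layer is expected to appear. The proof uses the periodicity in $t$, and we do not treat a box with four side walls.

### 1.5. Structure of the proof.

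We add the level lines one at a time, as in the recursion of [5]. Here the recursion acts on partition functions of Ising models with weak auxiliary fields. As a result, low temperature expansions are needed only for a flat interface and for an isolated step. In particular, we never estimate the interaction between level lines, which is the source of the pinning problem studied in [18].

Below, $C$ and $c$ are absolute positive constants. We first take $\beta$ large and then $L$ large. Put $w=\lceil\log^2L\rceil$, and write $\tilde O(1)$ for a quantity bounded by a fixed power of $\log L$.

#### 1.5.1. A general class of Ising measures.

Work on $\mathbb Z_L\times\mathbb Z_{4L}\times\{1,\dots,M\}$, with minus spins below and plus spins above. Unless stated otherwise, $M=L$. A field $g$ with values in $[0,\infty]$ multiplies the weight of $\sigma$ by $\exp(-2\sum_ug_u1_{\sigma_u=-})$. The resulting measure $\mathbb P_g$, with partition function $Z_g$, satisfies FKG and is stochastically increasing in $g$.

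Let $k_0=\lceil k/20\rceil$, $D_0=\lceil L^{1/10}\rceil$ and $D\in\{0,D_0\}$. The *inside* is $\mathcal S=\{D<y\le L-D\}$. The *depth* of a site is its distance from $\mathcal S^c$. For $k_0\le i\le k$ and $i\le j\le k+1$, define
$$g^{ij}(t,y,z)=\begin{cases}a_z&\text{outside }\mathcal S,\text{ if }z>i,\\ a_z&\text{in }\mathcal S,\text{ if }j\le k,\ z>j\text{ and }B_z<y\le L-B_z,\\0&\text{otherwise.}\end{cases}$$
This field is designed to hold the interface at height $i$ outside and at height $\min(j,k)$ inside.

The index $0$ stands for the side walls: $g^{0j}$ equals $g^{k_0j}$ for $1\le y\le L$, and equals $+\infty$ elsewhere. Write $\mathbb P_{ij}$ and $Z_{ij}$ for the corresponding measures and partition functions. For $D=0$ we have $\mathbb P=\mathbb P_{0,k+1}$. For $i\le j\le l$ with $k_0\le j\le k$,
$$g^{il}\vee g^{jj}=g^{ij},\qquad g^{il}\wedge g^{jj}=g^{jl}.\tag{1.1}$$

#### 1.5.2. Exchanging clusters.

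We use the classical duplication of variables, in the cluster form familiar from disagreement percolation [1] and cluster swapping [21].

Let $(\sigma,\sigma')\sim\mathbb P_g\otimes\mathbb P_{g'}$. A site is *positive* if $\sigma_u>\sigma'_u$, and *negative* if $\sigma_u<\sigma'_u$. Open each edge between two positive or two negative sites independently with probability $1-x^2$. Call the set of open edges $\omega$. *Clusters* are the open components of the set $\{\sigma\ne\sigma'\}$. To *flip* a cluster is to exchange $\sigma$ and $\sigma'$ on it.

**Lemma 1.2.**

1. *Flipping a family of clusters which is determined by $(\sigma+\sigma',\omega)$, and on which $g=g'$, preserves the joint law.*
2. *For every $\phi\ge0$,*
$$Z_gZ_{g'}\,\mathbb E_{g,g'}\phi(\sigma+\sigma',\omega)\le Z_{g\vee g'}Z_{g\wedge g'}\,\mathbb E_{g\vee g',g\wedge g'}\phi(\sigma+\sigma',\omega).\tag{1.2}$$
3. *Suppose $g\ge g'$. Given $\sigma+\sigma'$ and the other edges, an edge within $\{\sigma\ne\sigma'\}$ is closed with probability at most $3x^2$.*

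*Proof.* In the joint weight, an edge within $\{\sigma\ne\sigma'\}$ contributes $1-x^2$ if it is open and $x^2$ if it is closed, whatever the signs of the clusters. The other edges, and the sites where $\sigma=\sigma'$, contribute a function of $\sigma+\sigma'$ and $g+g'$. A cluster contributes $e^{-2\sum g'}$ if it is positive and $e^{-2\sum g}$ if it is negative. This gives the first claim.

Passing to $(g\vee g',g\wedge g')$ preserves the product of these two numbers and increases the larger one. Summing over signs gives (1.2).

If $g\ge g'$, the positive sign is the heavier one in every cluster. Splitting a cluster in two then multiplies the sum over signs by at most $2$. This gives the third claim. ∎

#### 1.5.3. Sparse sets.

A set of sites is *$r$-sparse* if it can be covered by cubes in such a way that every nearest-neighbour path of $w$ steps meets cubes of total side length at most $rw/100$. *Sparse* means $1$-sparse.

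Sparseness passes to subsets, and the parameters add under unions. Suppose $\mathbb Z_L$ is cut into intervals much longer than $w$. A set which is $r$-sparse over each interval is then $2r$-sparse. We shall often use that
$$\text{a 30-sparse set has no }*\text{-connected subset of diameter at least }w.\tag{1.3}$$
Indeed, such a subset gives a chain of distinct touching cubes of total side at least $w$. A cube of side $s$ can be crossed in $3s$ steps, so some path of $w$ steps meets total side at least $w/3$.

#### 1.5.4. Flat interfaces and single steps.

The next two propositions contain all the perturbative input. They are proved in the appendices. A *defect at level $i$* is a plus spin in a layer $z\le i$ or a minus spin in a layer $z>i$.

**Proposition 1.3.** *Consider $\mathbb P_{ii}$ with $k_0\le i\le k$, or $\mathbb P_{k,k+1}$ with $i=k$. Take $n$ disjoint intervals of $\mathbb Z_L$ of length at least $B_{k_0}$. The probability that the defects at level $i$ fail to be sparse over every one of them is at most $L^{2-50n}+e^{-L}$.*

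*Let $\mathbb P^*$ be the measure with $M=w$ and with field $a_z1_{z>k_0}$ everywhere. The same bound holds for $\mathbb P^*$, with $i=k_0$ and $n$ disjoint squares of columns of side $\lceil B_{k_0}\rceil$.*

A *free step* is a function which waits a time $T$, jumps by $\xi$, and then repeats independently. The law of $(T,\xi)$ is given in Appendix C. It has uniform exponential tails, $\xi$ is symmetric, and $\mathbf E\xi^2/\mathbf ET\to\mathsf v$ as $L\to\infty$. On the scales $(B_i,\ell_i)$, a free step therefore converges to standard Brownian motion.

**Proposition 1.4.** *Let $k_0<i\le k$. On an extension of $\mathbb P_{i-1,i}$ there are functions $S,S'$ on $\mathbb Z_L$ and a notion of* tidy *interval, all covariant under shifts of $t$, with the following properties.*

*On a tidy interval, $|S|,|S'|\le L/10$, and both functions have increments $\tilde O(1)$. Over such an interval, layer $i$ is minus exactly when $D+S(t)<y\le L-D-S'(t)$, except on a sparse set and within distance $\tilde O(1)$ of these two curves. Moreover:*

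*(a) With probability at least $C^{-L/B_i}$, the minus spins in layers $z\ge i$ at depth at most $2\ell_i$ form a sparse set.*

*(b) Let $J_1,\dots,J_n$ be disjoint intervals of length at least $B_i$, and let $F_b$ be an event for $(S,S')$ on $J_b$. Then*
$$\mathbb P_{i-1,i}\big(\text{for each }b,\ J_b\text{ is untidy or }F_b\text{ occurs}\big)\le C^{L/B_i}\big(\sqrt q+L^{-50}\big)^n+e^{-L}.$$
*Here $q$ is the supremum over $b$ of*
$$\mathbf E\Big[1_{F_b}\exp\Big(-a_i\sum_{t\in J_b}(|S(t)|+|S'(t)|)\Big)\Big]$$
*for two independent free steps. The supremum also runs over initial portions of arbitrary height and of length and oscillation $\tilde O(1)$.*

*(c) Let $D=0$ and $i=k+1-j$, with $j$ fixed. Then $[-TB_k,TB_k]$ is tidy with probability tending to one, and $\ell_k^{-1}S(B_k\,\cdot)$ is tight with continuous limits. Every limit $Y$, given its values outside an interval, is a Brownian bridge weighted by $e^{-\int\mathcal U(Y)}$. The function $\mathcal U\ge0$ is continuous, and $\mathcal U(y)=\lambda^{j-1}y$ for $y\ge0$.*

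Since $\mathbb P$ dominates $\mathbb P_{k,k+1}$, the first part of Theorem 1.1 follows from Proposition 1.3 and (1.3).

## 2. Confinement.

Let $\mathcal N_j(J,r)$ be the event that the plus spins in layers $z\le j$, over the interval $J$ and at depth at least $r$, do not form a sparse set. This event is increasing. Put $p_j(J,r)=\mathbb P_{0j}(\mathcal N_j(J,r))$.

### 2.1. Restoring sparseness.

The first lemma prevents the sparseness parameter from growing along the recursion.

**Lemma 2.1.** *Let $\sigma\sim\mathbb P_g$, where $g=g^{ii}$ on a set $\Lambda$ of columns. With probability at least $1-L^{-40}$, the following holds for every set of columns $E$ whose $w$-neighbourhood $E^+$ lies in $\Lambda$. If the plus spins in layers $z\le i$ are $20$-sparse over $E^+$, then they are sparse over $E$. The same holds for the minus spins in layers $z>i$.*

*Proof.* Take an independent $\sigma'\sim\mathbb P_{ii}$, and flip all clusters contained in $\Lambda$ to obtain $(\tilde\sigma,\tilde\sigma')$. By Lemma 1.2 and Proposition 1.3, we may assume that both $\sigma'$ and $\tilde\sigma'$ have sparse defects.

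A positive site is either a plus spin of $\sigma$ in a layer $z\le i$, or a defect of $\sigma'$. So the positive sites over $E^+$ are $21$-sparse. By (1.3), every positive cluster which meets $E$ stays in $E^+$ and is flipped. Hence every plus spin of $\sigma$ over $E$ in a layer $z\le i$ is a defect of $\tilde\sigma'$. The second claim is symmetric. ∎

### 2.2. Adding one line.

**Lemma 2.2.** *Let $k_0<j\le k+1$. Suppose that $p_{j-1}(J,\ell_j)\le\frac12$ whenever $|J|\le B_j$. Then*
$$Z_{0,j-1}Z_{j-1,j}\le C^{L/B_j}\,Z_{0j}Z_{j-1,j-1}.\tag{2.1}$$

*Proof.* Let $(\tau,\tau')\sim\mathbb P_{0,j-1}\otimes\mathbb P_{j-1,j}$. By FKG, with probability at least $4^{-L/B_j}$ the plus spins of $\tau$ in layers $z<j$ at depth at least $\ell_j$ are $2$-sparse. With probability at least $C^{-L/B_j}$, the minus spins of $\tau'$ in layers $z\ge j$ at depth at most $2\ell_j$ are sparse. This is Proposition 1.4(a), or Proposition 1.3 if $j=k+1$. When both events occur, (1.3) shows that no positive cluster joins $\mathcal S^c$ to depth $2\ell_j$.

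Now flip all clusters contained in $\mathcal S$, and weigh the result with the fields $(g^{0j},g^{j-1,j-1})$. This map is injective. The new fields coincide with the old ones outside $\mathcal S$, and are the old ones interchanged inside $\mathcal S$. So the weight changes only at sites of $\mathcal S$ which lie in unflipped clusters.

Negative sites can only increase the weight. Positive sites occupy at most $4\ell_jL$ columns, and each column costs a factor of at most $e^{4a_j}$. Since $a_j\ell_j=1/B_j$, (2.1) follows. ∎

**Lemma 2.3.** *Let $k_0<j\le k$, and assume (2.1). Let $|J|\le B_j$. Under $\mathbb P_{0j}$, the probability that the plus spins of layer $j$ over $J$ at depth at least $r$ fail to be $3$-sparse is at most $Ce^{-r/2\ell_j}+L^{-40}$.*

*Proof.* Call this probability $p$. Take $n=\lfloor L/\lceil B_j\rceil\rfloor$ disjoint intervals of length $\lceil B_j\rceil$. By FKG, the failure occurs over all of them with probability at least $p^n$. Add an independent $\sigma'\sim\mathbb P_{j-1,j-1}$ and require its defects to be sparse. This costs a factor of at most $2$.

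By (1.1), (1.2) and (2.1), the law of $\sigma+\sigma'$ is at most $C^n$ times the law of $\tau+\tau'$, with $\tau,\tau'$ as in the previous proof. Suppose that the two sums are equal. Then $\sigma=\tau'$ in layer $j$, except at the minus spins of $\sigma'$ and of $\tau$. Hence, for each of the $n$ intervals, one of the following holds:

- the minus spins of $\tau$ in layer $j$ are not sparse over it;
- it is untidy for $\tau'$;
- $\max(S,S')\ge r-\tilde O(1)$ somewhere on it.

The first alternative is a decreasing event, and $\mathbb P_{0,j-1}$ dominates $\mathbb P_{j-1,j-1}$. So Proposition 1.3 applies to it.

For the other two we use Proposition 1.4(b). On each interval, $a_j\sum|S|\ge(\max|S|-\operatorname{osc}S)/\ell_j$. Also $\mathbf Ee^{\operatorname{osc}S/\ell_j}\le C$. Therefore $q\le Ce^{-r/\ell_j}$. Summing over the alternatives gives
$$p^n\le C^n\big(e^{-r/2\ell_j}+L^{-50}\big)^n+C^ne^{-L}.$$
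Take $n$-th roots. ∎

### 2.3. The lowest layers.

**Lemma 2.4.** *Let $D=D_0$. Under $\mathbb P_{0k_0}$, with probability at least $1-L^{-40}$, the plus spins in layers $z\le k_0$ over $\mathcal S$ are $4$-sparse.*

*Proof.* Since $B_{k_0}\asymp L^{1/30}$, there is a square $\Lambda$ of side at most $D_0$ which is tiled by $n\ge L^{1/8}$ squares of side $\lceil B_{k_0}\rceil$. Let $\mathbb P^+_\Lambda$ be $\mathbb P^*$ with all spins outside $\Lambda$ frozen to plus. Its density with respect to the marginal of $\mathbb P^*$ on $\Lambda$ is at most $e^{C\beta wD_0}=e^{o(n)}$.

Call a tile bad if its plus spins in layers $z\le k_0$ are not sparse. By FKG and Proposition 1.3,
$$\prod_{\text{tiles}}\mathbb P^+_\Lambda(\text{the tile is bad})\le e^{o(n)}\big(L^{2-50n}+e^{-L}\big).$$
So some tile is bad with probability at most $L^{-49}$.

Given any square of the same size in $\mathcal S$, translate $\Lambda$ so that this tile coincides with it. The translate of $\Lambda$ lies in $\{1\le y\le L\}$, so the translate of $\mathbb P^+_\Lambda$ dominates $\mathbb P_{0k_0}$. A union bound over the squares finishes the proof. ∎

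### 2.4. The recursion.

**Theorem 2.5.** *Let $D=D_0$, $k_0\le j\le k$ and $r\ge\ell_{k_0}$. Then*
$$p_j(J,r)\le C\sum_{k_0<i\le j}\Big(1+\frac{|J|}{B_i}\Big)e^{-r/2\ell_i}+L^{-30}.\tag{2.2}$$

*Proof.* Suppose that (2.1) holds at all levels in $(k_0,j]$. Let $J^+$ be the $w$-neighbourhood of $J$. For $k_0<i\le j$, Lemmas 2.3 and 2.1 give
$$p_i(J,r)\le p_{i-1}(J^+,r-w)+C\Big(1+\frac{|J|}{B_i}\Big)\big(e^{-r/2\ell_i}+L^{-40}\big).$$
Here we used that $\mathbb P_{0,i-1}$ dominates $\mathbb P_{0i}$, and that $g^{0i}=g^{ii}$ on $\mathcal S$.

Iterate down to level $k_0$, where Lemmas 2.4 and 2.1 apply. The total loss in $r$ is $\tilde O(1)=o(\ell_{k_0})$. We obtain (2.2) at level $j$, with an absolute constant.

For $|J|\le B_{j+1}$, it follows that
$$p_j(J,\ell_{j+1}/2)\le C\sum_{n\ge1}\lambda^{2n/3}e^{-\lambda^{n/3}/4}+L^{-30}\le\tfrac12,\tag{2.3}$$
because $\lambda$ is large. By Lemma 2.2, (2.1) holds at level $j+1$. The theorem follows by induction. ∎

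**From now on $D=0$, $\ell=\ell_k$ and $B=B_k$.** Lowering $D$ lowers the field $g^{0j}$, and $D_0=o(\ell_j)$ for $j\ge k/2$. So (2.3) and Lemma 2.2 show that (2.1) also holds with $D=0$, for $k/2<j\le k+1$.

Furthermore, every $\mathbb P_{0j}$ dominates $\mathbb P$. Hence, for fixed $j$, $T$ and $r>0$,
$$\limsup_{L\to\infty}\mathbb P\big(\mathcal N_{k+1-j}([-TB,TB],r\ell)\big)\le C(1+T)\sum_{n\ge j-1}\lambda^{2n/3}e^{-r\lambda^{n/3}/2}.\tag{2.4}$$
Off this event, (1.3) gives $X^L_j\le r+o(1)$ on compact subsets of $(-T,T)$. By stationarity, every limit of $X^L$ therefore satisfies the two growth conditions of Section 1.3.

## 3. Tightness and separation of the lines.

Fix $j$ and put $z=k+1-j$. In this section, $K$ denotes constants which may depend on $\beta$, $j$ and $T$.

### 3.1. Comparison with independent steps.

Let $\sigma\sim\mathbb P$ and $\sigma^i\sim\mathbb P_{ii}$. Let $\tau^1,\dots,\tau^4$ have laws $\mathbb P_{0,z-2}$, $\mathbb P_{z-2,z-1}$, $\mathbb P_{z-1,z}$ and $\mathbb P_{z,k+1}$. All are independent. We claim that, for $\phi\ge0$,
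$$\mathbb E\,\phi(\sigma+\sigma^z+\sigma^{z-1}+\sigma^{z-2})\le K^{L/B}\,\mathbb E\,\phi(\tau^1+\tau^2+\tau^3+\tau^4).\tag{3.1}$$

Put $N_{il}=Z_{il}/Z_{ii}$. Three applications of (1.2) give (3.1) with the constant
$$Z_{0,z-2}\,N_{z-2,z-1}\,N_{z-1,z}\,N_{z,k+1}\,/\,Z_{0,k+1}.$$
Taking $\phi=1$ in (1.2) gives $N_{z,k+1}\le\prod_{i=z+1}^{k+1}N_{i-1,i}$. Multiplying (2.1) over the levels $z-1,\dots,k+1$ then proves the claim.

The following observation turns (3.1) into a local statement.

**Lemma 3.1.** *Let $n\to\infty$ with $n=o(L)$, and let the events $E_1,\dots,E_n$ have a common probability $p$. Suppose that*
$$\mathbb P\Big(\bigcap_{b\in\mathcal A}E_b\Big)\le K^n\varepsilon^{|\mathcal A|}+e^{-L/2}$$
*for every set of indices $\mathcal A$. Then $\limsup p\le2\log(2K)/\log(1/\varepsilon)$.*

*Proof.* With probability at least $p/2$, at least $pn/2$ of the events occur. Therefore $p/2\le(2K)^n\varepsilon^{pn/2}+o(1)$. ∎

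### 3.2. Tightness and absence of contacts.

Let $f$ be a function on $J$ with $|f|\le L/10$ and increments $\tilde O(1)$. We say that a layer *follows* $f$ on $J$ if, over $J$ and for $|y|\le L/2$, it is minus exactly when $y>f(t)$, except on a $7$-sparse set and within distance $\tilde O(1)$ of the curve.

If layer $z$ of $\sigma$ follows $f$, then $\gamma_z=f+\tilde O(1)$ away from the ends of $J$. Indeed, by (1.3) there is no long plus path beyond the curve. On the wall side of the curve all $*$-components of minus spins are small, so by planar duality the plus cluster of the wall fills that side up to small holes.

**Proposition 3.2.** *For every $T$, with probability tending to one, layer $z$ follows $\gamma_z$ on $[-TB,TB]$. The lines $X^L$ are tight, and every limit satisfies $X_1>X_2>\cdots$ at all times.*

*Proof.* Take $n\asymp L/B$ disjoint intervals $J_b$ of length $\lceil9TB\rceil$, with $T\ge1$. Let $F$ be a set of pairs of functions on such an interval. Let $E_b$ be the event that there is no pair $(f,f')\notin F$ which layers $z$ and $z-1$ follow on $J_b$.

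Suppose that the three configurations $\sigma^i$ have sparse defects, and that the two sums in (3.1) are equal. Then $\sigma=\tau^3$ in layer $z$, except at the defects of the $\sigma^i$, the minus spins of $\tau^1,\tau^2$, and the plus spins of $\tau^4$. Similarly $\sigma=\tau^2$ in layer $z-1$, except at the defects of the $\sigma^i$, the minus spins of $\tau^1$, and the plus spins of $\tau^3,\tau^4$.

Each exceptional set coming from a $\tau$ is stochastically dominated by defects of a flat measure, so Proposition 1.3 applies to it. If all these sets are sparse over $J_b$, then $E_b$ requires that $J_b$ be untidy for $\tau^2$ or $\tau^3$, or that their functions $S$ form a pair in $F$. For the last case, condition on $\tau^2$ and apply Proposition 1.4(b) to $\tau^3$.

For any set $\mathcal A$, one of these finitely many alternatives holds for a fixed fraction of its indices. So the hypothesis of Lemma 3.1 holds with $\varepsilon=(\sqrt q+L^{-50})^c$. We make three choices of $F$.

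- Take $F=\emptyset$. This proves the first assertion.
- Let $F$ be the set where $f$ oscillates by more than $\eta\ell$ within some time $\rho B$. By Donsker's theorem, $\limsup_Lq\to0$ as $\rho\to0$. Together with (2.4), this proves tightness.
- Let $F$ be the set where the minimum of $f-f'$ over the middle third of the interval lies in $[-\rho\ell,\rho\ell]$. The increment of a free step over the first third is asymptotically Gaussian, so $\limsup_Lq\le C\rho$, uniformly in $f'$. Hence, in the limit, $\min_{[-T,T]}(X_j-X_{j+1})\ne0$ almost surely, with $T$ replaced by $3T/2$.

It remains to show that $X_j\ge X_{j+1}$. Pair $\sigma$ with $\sigma^{z-1}$. If $X^L_j<X^L_{j+1}-\eta$ on some time interval, then between the two lines layer $z$ is negative and layer $z-1$ is positive, apart from sparse exceptions. So there is a square of side $s=\lceil L^{1/4}\rceil$ in which at least half of the vertical edges between these layers lie within $\{\sigma\ne\sigma^{z-1}\}$ and are closed.

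Apply (1.2) once, bounding the constant as in (3.1), and use the third part of Lemma 1.2. The probability of such a square is at most
$$K^{L/B}\,4L^2\,2^{s^2}(3x^2)^{s^2/2}.$$
This tends to zero, since $L/B\asymp L^{1/3}$. ∎

## 4. The Brownian Gibbs property.

Let $X$ be a subsequential limit of $X^L$. We shall exchange an excursion of $X_j$ with an excursion of an independent single step. Keep the notation $z=k+1-j$.

### 4.1. The configuration between the lines.

**Lemma 4.1.** *Fix $T$ and $\eta>0$. With probability tending to one, the following sets are sparse over $\{|t|\le TB,\ \eta\ell\le y\le\sqrt L\}$:*

- *the plus spins in layers at most $z$ with $y\ge\gamma_z(t)+\eta\ell$;*
- *the minus spins in layers at least $z$ with $y\le\gamma_z(t)-\eta\ell$.*

*Proof.* For $k-i$ bounded, $g^{ii}$ vanishes on $\{1\le y\le2\sqrt L\}$, so Lemma 2.1 applies there.

By (2.4), the plus spins in layers at most $z-n$ with $y\ge\eta\ell/2$ are sparse, with a probability close to one when $n$ is large. Now add the layers $i=z-n+1,\dots,z$ one at a time. Layer $i$ follows $\gamma_i\le\gamma_z$, so its plus spins beyond $\gamma_z+\eta\ell/2$ are $7$-sparse. Lemma 2.1 makes the union sparse again, in a region which is smaller by $\tilde O(1)$. This proves the first claim.

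For the second, start from the minus spins in layers above $k$. They are sparse by comparison with $\mathbb P_{k,k+1}$. Then add the layers $k,\dots,z$ in the same way. ∎

### 4.2. Exchanging an excursion.

Let $\tau\sim\mathbb P_{z-1,z}$ be independent of $\sigma$. Along a further subsequence, its rescaled step converges to a process $Y$ as in Proposition 1.4(c). The law of $\tau$ lies between $\mathbb P_{zz}$ and $\mathbb P_{z-1,z-1}$ in the stochastic order. So, with high probability, its plus spins below layer $z$ and its minus spins above layer $z$ are sparse.

Fix $s_0$ and $y_0>0$, and put $X_0=\infty$. Let $\mathcal V$ be the event that:

- $y_0$ lies strictly between $X_j(s_0)$ and $Y(s_0)$;
- the maximal interval $I\ni s_0$ on which $X_j\ne Y$ is bounded;
- $X_{j+1}<Y<X_{j-1}$ on the closure of $I$.

Exchanging $X_j$ and $Y$ on $I$ is an involution of $\mathcal V$.

**Proposition 4.2.** *This involution preserves the law of $(X,Y)$ restricted to $\mathcal V$.*

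*Proof.* In layer $z$, take the square of side $100w$ centred at $(s_0B,y_0\ell)$. Suppose that exactly one cluster of $(\sigma,\tau)$ contains an open path of diameter $10w$ inside this square, and that this cluster lies in $\{1\le y\le\sqrt L\}$. Then flip it. Otherwise do nothing.

Neither measure has a field in that region. So the resulting pair $(\tilde\sigma,\tilde\tau)$ has the law of $(\sigma,\tau)$. Pass to a joint limit $(X,Y,\tilde X,\tilde Y)$. It suffices to show that, on $\mathcal V$, the pair $(\tilde X,\tilde Y)$ is the image of $(X,Y)$.

We have $\tilde\sigma+\tilde\tau=\sigma+\tau$. In the layers under consideration, all four configurations are determined by their lines up to sparse sets. It follows that $\tilde X_i=X_i$ for $i\ne j$, and that
$$\{\tilde X_j(s),\tilde Y(s)\}=\{X_j(s),Y(s)\}\quad\text{for all }s.\tag{4.1}$$

Suppose that $Y<X_j$ on $I$. Given $X$, the minimum and the maximum of $Y-X_j$ over any rational interval are almost surely nonzero, because $Y$ is locally absolutely continuous with respect to Brownian motion. So $Y>X_j$ at times arbitrarily close to each end of $I$.

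Consequently the region $\{s\in\bar I,\ Y\le y\le X_j\}$ is surrounded by arbitrarily close shells of positive width which avoid both $\{Y\le y\le X_j\}$ and $\{y\le X_{j+1}\}$. Over such a shell, a positive site is one of the following:

- a plus spin of $\sigma$ below layer $z$;
- a minus spin of $\tau$ above layer $z$;
- a site of layer $z$ where $\sigma$ or $\tau$ deviates from the profile given by its line.

By Lemma 4.1 these sites form a $10$-sparse set. By (1.3), no positive cluster crosses the shell.

In the marked square, the sites which are not positive are $8$-sparse. The endpoints of closed edges between positive sites are sparse with high probability, by a union bound over paths. By (1.3) and planar duality, exactly one cluster qualifies, and it is positive. It stays inside the shell, so it is flipped.

Thus nothing changes outside $\bar I$, while $\tilde X_j(s_0)\le y_0$. By (4.1) and continuity, the two lines are exchanged on all of $I$.

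If $Y>X_j$ on $I$, the same argument applies to negative sites. One uses the second part of Lemma 4.1 for layer $z+1$. When $j=1$, one uses instead the sparseness of the minus spins above layer $k$. ∎

### 4.3. Proof of Theorem 1.1.

Fix $u<s_0<v$. Let $\mathsf K$ be the kernel which resamples a path on $[u,v]$ as a Brownian bridge weighted by $e^{-\int\mathcal U}$. The law of $Y$ is reversible for $\mathsf K$. Let $X'$ be obtained from $X$ by applying $\mathsf K$ to $X_j$.

Let $\mathcal E$ be the event that $(X,Y)$ and $(X',Y)$ both belong to $\mathcal V$, that $X'$ is strictly ordered, and that $Y>\max(X_j,X_j')$ on $[u,v]$. On $\mathcal E$, the exchange sends these two pairs to pairs which have the same first component and whose second components are related by $\mathsf K$. By Proposition 4.2 and reversibility, the law of $(X,X')$ restricted to $\mathcal E$ is symmetric.

The conditional probability of $\mathcal E$ given $(X,X')$ is a symmetric function. Sum it over rational $y_0$ with summable positive weights. The sum is positive whenever $X$ and $X'$ are both strictly ordered, since $Y$ has full support. Dividing by it, we find that the law of $(X,X')$, restricted to the event that $X'$ is strictly ordered, is symmetric.

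This identifies the law of $X_j$ on $[u,v]$ given everything else. It is a Brownian bridge weighted by $e^{-\lambda^{j-1}\int X_j}$ and conditioned to stay between its neighbours.

It remains to pass from one line to $n$ lines. Condition on everything except $X_1,\dots,X_n$ on $[u,v]$, and let $\pi$ be the Gibbs law of Section 1.3. Resample the lines one at a time, in the order $1,\dots,n$ and then $n,\dots,1$. This preserves both the conditional law and $\pi$.

The resulting kernel has a strictly positive density with respect to $\pi$. Indeed, any ordered family can be changed into any other by passing through a neighbourhood of their pointwise maximum. So the invariant law is unique, and the conditional law is $\pi$.

By (2.4) and the theorem of [4], $X$ has law $\mu_\lambda$. ∎

## Appendix A. Contours of the interface.

We use the cluster expansion of [19] and the wall decomposition of [11, 16], followed by Pirogov–Sinai arguments in the style of [22]; see also [13, Chapters 5 and 7].

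The fields in the appendices are those of Propositions 1.3 and 1.4. Put $\|g\|=\sum_z\max g(\cdot,z)$, so that $\|g\|=O(L^{-1/20})$. Let $\|g\|_u$ be the same norm within distance $w$ of the column $u$. We write $\epsilon$ for constants which tend to zero as $\beta\to\infty$.

### A.1. Removing the bubbles.

Split the plaquettes which separate unequal spins into connected components. A component crosses either every column an even number of times, in which case it is a *bubble*, or every column an odd number of times. By the Peierls bound, except with probability $e^{-L^2}$ there is only one component of the second kind. Call it $\mathcal I$, and let $\sigma^{\mathcal I}$ be the configuration with all bubbles erased.

Given $\mathcal I$, the bubbles in each phase form a polymer gas with weights $x^{|\gamma|}e^{O(\|g\||\gamma|)}$. Its cluster expansion gives $\mathcal I$ the weight
$$x^{|\mathcal I|}\exp\Big(-\sum_{\sigma^{\mathcal I}_v=-}\hat g_v+\sum_{\Gamma\text{ touching }\mathcal I}\Phi(\Gamma,\mathcal I)\Big).\tag{A.1}$$
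Here $\Gamma$ runs over connected sets of plaquettes, and $|\Phi|\le(Cx)^{|\Gamma|}$.

In zero field, $\Phi$ is analytic in $x$. It equals a translation invariant function of $\Gamma$ if $\Gamma$ lies between the floor and the ceiling, and it vanishes otherwise. The field changes $\Phi$ by at most $\|g\|(Cx)^{|\Gamma|}$, in a way which depends only on the columns of $\Gamma$. The term $\hat g-2g$ is the difference of the local pressures of the two phases. Its absolute sum over a column $u$ is at most $\epsilon\|g\|_u+e^{-w}$.

We make the interaction positive by the device of [12]. For each plaquette of $\mathcal I$ which touches $\Gamma$, add $(2Cx)^{|\Gamma|}$ to $\Phi$. Compensate by a constant factor per plaquette. Call the new interaction $\Phi'$. Given $\mathcal I$, *select* each $\Gamma$ independently with probability $1-e^{-\Phi'}$. A selected set then carries the weight $e^{\Phi'}-1$. We discard sets of horizontal diameter above $L/10$, which changes all weights by a factor $1+O(e^{-L})$.

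### A.2. Contours.

A column is *regular with label $h$* if, within distance $2$ of it, there is no selected set and $\mathcal I$ is the flat surface between layers $h$ and $h+1$. A *contour* $G$ is a $*$-connected component of irregular columns, called its support, together with the plaquettes and selected sets above it. Its *hull* is its support together with its holes.

The size $\|G\|$ is the number of its plaquettes of $\mathcal I$, minus the number of its columns, plus the total size of its selected sets.

The weight of a configuration is a product of factors $\rho(G)$ over contours and factors $e^{-e_h(u)}$ over regular columns, where $e_h(u)=\sum_{z\le h}\hat g(u,z)$. As usual, $|\operatorname{supp}G|\le C\|G\|$, and at most $C^n$ contours of size $n$ contain a given column and have a given adjacent label. By (A.1),
$$0\le\rho(G)\le(Cx)^{\|G\|},\qquad|\log\rho(G)-\log\rho^0(G)|\le C\|g\|\,\|G\|,\tag{A.2}$$
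where the superscript $0$ refers to zero field.

Let $\rho^\infty$ be the zero-field weight without floor and ceiling. It is invariant under vertical shifts. It equals $\rho^0(G)$ unless $G$ reaches the floor or the ceiling.

Let $\mathcal Z_h(V)$ be the partition function in a simply connected set $V$ with surrounding label $h$. Let $\mathcal Z_\infty(V)$ be its analogue with weights $\rho^\infty$, which is a convergent polymer gas of contour shapes. For a contour with exterior label $h$, and holes $V$ with labels $h(V)$, put
$$\mathcal K_h(G)=\rho(G)\,e^{\sum_{\operatorname{supp}G}e_h}\prod_V\mathcal Z_{h(V)}(V)/\mathcal Z_h(V).$$

**Lemma A.1.** *Fix $C_1$. There is $x_0>0$ such that the following holds in zero field, for complex $|x|\le x_0$. If $d\le\min(h,M-h)+1$ and $\operatorname{diam}\operatorname{supp}G\le C_1d$, then*
$$|\mathcal K_h(G)|\le(C|x|)^{\|G\|}.$$
*Let $n$ be the largest total size of the contours inside $G$ whose hulls contain a common column. For real $x$, the bound remains true if configurations in the numerators receive the extra weight $x^{-n/2}$.*

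*Proof.* Summing over shapes gives $|\mathcal Z_{h'}(V)-1|\le e^{\epsilon|V|}-1$. This settles the case of bounded $d$. For large $d$, we claim that
$$|\mathcal Z_{h'}(V)/\mathcal Z_\infty(V)-1|\le\tfrac12\quad\text{if }|h'-h|\le d/2\text{ and }\operatorname{diam}V\le C_1d.\tag{A.3}$$

Write $\rho=\rho^\infty+(\rho-\rho^\infty)$ and expand. Let $\mathcal F$ consist of the contours which carry the second term and of all contours surrounding them. The other contours sum to $\mathcal Z_\infty(V)e^{O(\|\mathcal F\|)}$. So the left side of (A.3) is at most $\sum_{\mathcal F\ne\emptyset}(C|x|)^{\|\mathcal F\|}$.

Call a hole *deep* if its label differs from $h'$ by at least $d/8$. Let $\mathcal F_1$ be the set of members of $\mathcal F$ which lie in no deep hole. A row which meets a deep hole crosses at least $d/8$ vertical plaquettes of $\mathcal F_1$. So the deep holes have total area at most $CC_1\|\mathcal F_1\|$, and summing over $\mathcal F\setminus\mathcal F_1$ costs at most $e^{\epsilon CC_1\|\mathcal F_1\|}$.

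Suppose that $\mathcal F_1$ has $r$ innermost members. Each of them, together with the members of $\mathcal F$ inside it, reaches the floor or the ceiling. Hence $\|\mathcal F\|\ge rd/8$, and we may extract a factor $|x|^{rd/32}$ from the weight before summing. Choose a column in the support of each innermost member. Every member of $\mathcal F_1$ has one of these columns in its hull, so the remaining sum is at most $(2|V|)^r$. The total is at most $\sum_{r\ge1}(2|V||x|^{d/32})^r$, which proves (A.3).

The holes of $G$ with $|h(V)-h|>d/2$ have total area at most $CC_1\|G\|$, by the same count of rows. For these we use the trivial bound on the numerator, together with $|\mathcal Z_h(V)|\ge\frac12e^{-\epsilon|V|}$. For the other holes we use (A.3).

For the last assertion, sum over the column which realises $n$. Multiply the weight of each contour $G'$ whose hull contains this column by $x^{-\|G'\|/2}$. This changes $\mathcal Z_\infty$ by a factor of at most $2$, and the argument above is unaffected. ∎

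### A.3. Small and large contours.

Fix a small absolute constant $\delta$. Put
$$d(h)=\min(h,M-h,k)+1,\qquad\theta_h=x^{10^4d(h)}.$$
A contractible contour with exterior label $h$ is *small* if its support has diameter at most $C_1d(h)$. Choose $C_1=C_1(\delta)$ so large that
$$\sum(ex^\delta)^{\|G\|}\le\theta_h/2,$$
where the sum is over the contours with exterior label $h$ which are not small and contain a given column. Note that $\theta_h\le L^{-110}$ when $d(h)\ge k_0$.

By (A.2) and Jensen's inequality, the field changes $\log\mathcal Z_h(V)$ by $O(\|g\||V|)$. Hence it changes $\log\mathcal K_h(G)$ by $O(\|g\|(\|G\|+|\operatorname{hull}G|))$. Therefore, for each $h$, the small contours with weights $\mathcal K_h$ form a convergent polymer gas. Spread each term of its cluster expansion uniformly over its hull, and let $f_h(u)$ be the resulting free energy of column $u$, including $e_h(u)$.

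Let $f_\infty$ be the free energy of $\rho^\infty$. Define $\mathsf V(h)$ as $f_h-f_\infty$, computed in zero field with $M=\infty$ and $d=h+1$. By Lemma A.1, $\mathsf V(h)$ is analytic and bounded by $1$ on $|x|\le x_0$. The preceding estimates give
$$f_h(u)=f_\infty+\mathsf V(\min(h,M-h))+2\sum_{z\le h}g(u,z)+O(\epsilon\|g\|_u+L^{-100}).\tag{A.4}$$
Here the more distant of the floor and the ceiling affects only Taylor coefficients of order at least $M/2$. It is therefore negligible, by the Schwarz lemma.

A contour is *large* if it is not small and does not lie inside a small contour. Columns outside the supports of the large contours are *free*, and the large contours give them labels $h(u)$. A family $\mathcal G$ of large contours has weight
$$\prod_{G\in\mathcal G}\rho(G)\,\exp\Big(-\sum_{u\text{ free}}f_{h(u)}(u)+\sum_Q\Theta(Q,\mathcal G)\Big).\tag{A.5}$$
The last sum collects the boundary clusters according to the smallest rectangle $Q$ containing a neighbourhood of their hull. It runs over rectangles which meet the supports. The term $\Theta(Q,\mathcal G)$ depends only on the labelled partition of $Q$, and $|\Theta|\le e^{-c\beta\operatorname{diam}Q}$.

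**Lemma A.2.** *We have*
$$\sum_{\mathcal G}x^{\delta\|\mathcal G\|}\exp\Big(-\sum_{u\text{ free}}\theta_{h(u)}\Big)\le4M.$$
*For families of contractible contours in a region with a prescribed label, the bound is $1$.*

*Proof.* We prove the second claim by induction on the region. Summing inside the holes reduces it to a sum over families of mutually external contours.

Mark each possible contour with the prescribed exterior label independently, with probability $(ex^\delta)^{\|G\|}$. For a given family, consider the event that its members are marked and that all other marked contours lie in their holes. By the choice of $C_1$, the probability of this event is at least the corresponding summand. These events are disjoint, so the sum is at most $1$.

Non-contractible contours have size at least $cL$, so they contribute $o(1)$. In their absence there are $M+1$ choices of the ambient label. ∎

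**Lemma A.3.** *Condition on the large contours. Over the free columns with $h(u)\in[k_0,k]$, consider the defects at level $h(u)$. Take $n$ disjoint intervals or squares as in Proposition 1.3. The probability that these defects fail to be sparse over every one of them is at most $L^{-100n}$.*

*Proof.* Cover each bubble $\gamma$ by a cube of side $C|\gamma|$. Cover the defects caused by an outermost small contour $G$ and its interior by a cube of side $C(\|G\|+n_G)$, where $n_G$ is the quantity in Lemma A.1.

The probability that given small contours are all outermost is at most the product of their weights $\mathcal K_h$. Given $\mathcal I$, bubbles obey the Peierls bound. With the last part of Lemma A.1, we obtain, for every finite set $P$ of sites,
$$\mathbb E\exp\Big(10^3\sum_{\text{cubes meeting }P}\text{side}\Big)\le e^{|P|}.$$

Keep a fixed fraction of the $n$ regions, chosen at mutual distance at least $B_{k_0}$. Each has a path of $w$ steps which witnesses the failure. A cube which meets $r\ge2$ of these paths has side at least $rw$. So the union of the paths meets cubes of total side at least $w/100$ per path. Since each path can be chosen in at most $CL^36^w$ ways, Markov's inequality gives the bound $e^{-cwn}$. ∎

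## Appendix B. The area tilts are geometric.

**Proposition B.1.** *We have $\mathsf V(0)=x^4(1+O(x))$, and $\mathsf V(h+1)/\mathsf V(h)=x^4(1+O(x))$ uniformly in $h$. Moreover, there is $A>0$ such that*
$$\mathsf V(h-1)-\mathsf V(h)=A\lambda^{-h}(1+o(1))\quad\text{as }h\to\infty.$$

*Proof.* We decompose long vertical excitations at their narrowest places, in the spirit of [2]. We do this at the level of formal power series in $x$, and afterwards use analyticity. Up to order $20h$, the series $\mathsf V(h)$ is the formal change in free energy per column caused by the floor.

**Cutting the gaps.** Put $n_u=1_{\sigma_u=+}$. Call the space between layers $z$ and $z+1$ *gap $z$*. For $0\le z\le h$, give each edge $uv$ across gap $z$ the weight
$$x^{n_u+n_v}(1+s_z\kappa\,n_un_v),\qquad\kappa=x^{-2}-1.$$
For $s_z=1$ this is the Ising weight. For $s_z=0$ the two sides decouple, and each sees a minus boundary.

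Consider two systems in the whole space: one with a flat interface in gap $h$, and one in the minus phase. Take the difference of their formal pressures per column, and expand it in the variables $s_z$. Setting $s_0=0$ creates the floor, so $\mathsf V(h)$ is the sum of the terms which contain $s_0$. If such a term omits some other $s_z$, it is the same in both systems and cancels. So only terms which contain every $s_z$ remain.

The order in $x$ of a cluster is at least the sum of its perimeters within the layers. A gap of degree one in $s_z$ forces perimeter at least $4$ in the layer below it. A gap of higher degree forces perimeter at least $6$. The same holds for the layer above, except for gap $h$. The leading term is a single column of $h+1$ plus spins, so
$$\mathsf V(h)=x^{4h+4}(1+O(x))\quad\text{for each fixed }h.\tag{B.1}$$

**Renewal.** At $s_z=0$, the derivative of the pressure in $s_z$ is $\kappa\langle n_u\rangle_{\rm below}\langle n_v\rangle_{\rm above}$. Differentiating at further gaps inserts, for each slab in between, a factor $\kappa\sum_{u'}\operatorname{Cov}(n_v,n_{u'})$. Here $v$ lies in the bottom layer of the slab, and $u'$ runs over its top layer.

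Decompose each term according to its gaps of degree one. This gives
$$\sum_h\mathsf V(h)x^{-4h}\zeta^h=\mathsf d(\zeta)+\frac{\mathsf b(\zeta)\,\mathsf t(\zeta)}{1-\mathsf k(\zeta)}.$$
Here $\mathsf d$ collects the terms with no such gap, and $\mathsf b,\mathsf k,\mathsf t$ correspond to the bottom, intermediate and top slabs. By the perimeter count, the coefficient of $\zeta^n$ in each of these four series has order at least $2n-2$. Moreover $\mathsf k_0=0$ and $\mathsf k_1=1+O(x)$.

There is therefore a formal series $r=1+O(x)$ with $\mathsf k(1/r)=1$. We can write $1-\mathsf k(\zeta)=(1-r\zeta)\mathsf q(\zeta)$, where $\mathsf q_0=1$ and $\mathsf q_n=\sum_{l>n}\mathsf k_lr^{n-l}$ has order at least $2n$. Multiplying the generating function by $1-r\zeta$ yields
$$\mathsf V(h+1)-rx^4\,\mathsf V(h)=O(x^{6h}).\tag{B.2}$$

**Analyticity.** By (B.1) and (B.2), $\mathsf V(h+2)\mathsf V(h)-\mathsf V(h+1)^2$ vanishes to order $10h$. It is bounded on $|x|\le x_0$. By the Schwarz lemma, its modulus is at most $2(|x|/x_0)^{10h}$.

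Now let $x$ be real and small, and put $r_h=\mathsf V(h+1)/\mathsf V(h)$. For $h\le40$, (B.1) gives $r_h=x^4(1+O(x))$. For $h\ge40$, as long as the ratios up to $r_h$ exceed $x^4/2$, we have
$$|r_{h+1}-r_h|\le C^hx^{2h-12}.$$
By induction, $r_h=x^4(1+O(x))$ for all $h$, and $r_h$ converges exponentially fast.

The series $\chi(h)=4x^{4h+10}(1+O(x))$ is also analytic and bounded on a fixed disc. It has the same decomposition, with the same $\mathsf k$, so it satisfies (B.2) with the same $r$. The same induction applies to its ratios. Finally, $\mathsf V(h+1)\chi(h)-\mathsf V(h)\chi(h+1)$ vanishes to order $10h$, so the two sequences of ratios have the same limit. That limit is $1/\lambda$. ∎

## Appendix C. Proofs of Propositions 1.3 and 1.4.

Let $h_*(u)$ be the intended label. It equals $i$ everywhere in Proposition 1.3. In Proposition 1.4 it equals $i$ on $\mathcal S$ and $i-1$ elsewhere. Put
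$$\Delta_h(u)=f_h(u)-\theta_h-f_{h_*(u)}(u),\qquad H(\mathcal G)=2\beta(1-2\delta)\|\mathcal G\|+\sum_{u\text{ free}}\Delta_{h(u)}(u).$$
Divide all weights by $\exp(-\sum_uf_{h_*(u)}(u))$. By (A.5) and Lemma A.2, any set of families has total weight at most
$$4M\max_{\mathcal G}e^{-H(\mathcal G)}.\tag{C.1}$$

### C.1. Flat interfaces.

The empty family with label $i$ has weight $1$. By (A.4) and Proposition B.1, $\Delta_i\ge-L^{-100}$, and $\Delta_h\ge0.9a_{i+1}$ for $h\ne i$. The exception is formed by the columns where layer $i+1$ has no field. There we only have $\Delta_h\ge-1.1a_{i+1}$.

The exceptional columns fill at most a quarter of a row. They contribute at least $-2$ per row, since $a_{i+1}B_{i+1}\to0$ and $La_{k+1}\le1$. In a row which meets a contour, this is absorbed by the term $\|\mathcal G\|$. A free row with a wrong label costs at least $La_{i+1}\ge1/\lambda$. Under $\mathbb P^*$ there are no exceptional columns.

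Consider one of the $n$ regions, and suppose that it is not entirely free with label $i$. There are two cases.

- None of its rows is free with label $i$. Then half of its rows meet contours, or half are free with a wrong label. Either way it contributes at least $L^c$ to $H$.
- One of its rows is free with label $i$. Then the region meets a contour which is non-contractible, or surrounds that row, or has exterior label $i$. Such a contour has $\beta\|G\|\ge c\delta^{-1}\log L$, and it meets at most $C(1+\|G\|/B_{k_0})$ regions.

So each such region costs a factor $L^{-100}$ in (C.1). Lemma A.3 handles the remaining regions. This proves Proposition 1.3. ∎

### C.2. Locating the two steps.

Now consider $\mathbb P_{i-1,i}$. A label on the wrong side of $i-\frac12$ has $\Delta_h\ge0.9a_i$. The negative values of $\Delta$ add up to $o(1)$ in each row. Two straight steps along the boundaries of $\mathcal S$ have weight at least $x^{2L}e^{-L}$.

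By (C.1), except with probability $e^{-2L}$, we have $\|\mathcal G\|\le(2+5\delta)L$, and at most $5\beta L/a_i\le5L^2/\beta$ free columns are on the wrong side. This is where we use $La_k\ge\beta^2$.

Hence all but $O(L/\beta)$ rows contain two plaquettes normal to the $y$-axis. Apart from these plaquettes, $\mathcal G$ has size at most $6\delta L$. A straight line of such plaquettes either winds around the torus, or ends at a plaquette normal to the $t$-axis. Therefore the supports meet at most $C\delta L$ of the circles $\{y=\text{const}\}$.

For small $\delta$, all but $L/100$ of these circles are thus free and on the correct side. The labels of the free circles have total variation less than $3$. So they equal $i-1$ and $i$, and they change exactly twice.

Each change is caused by a winding contour of size at least $L$. These contours $G_1,G_2$ lie within distance $L/50$ of the two boundaries of $\mathcal S$. All other large contours have total size at most $5\delta L$, so they are contractible.

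### C.3. Renewal structure of a step.

The construction is a standard low temperature one; compare [12, 18, 20]. Give a winding contour $G$, with labels $i-1$ and $i$ on its two sides, the zero-field weight
$$\rho^0(G)\prod_{\text{holes }V}\mathcal Z^0_{h(V)}(V)\,\exp\Big(f_\infty|\operatorname{hull}G|+\sum_Q\Theta^0(Q,G)\Big).$$
Here $\Theta^0$ accounts for the two outer regions. Make it positive by adding $2e^{-c\beta\operatorname{diam}Q}|Q\cap\operatorname{supp}G|$, and select rectangles as in Section A.1.

A row is *clean* if no selected rectangle meets it, and $G$ is a straight unit step without selected sets within distance $10$ of it. The absence of clean rows has probability at most $e^{-c\beta L}$. A *piece* is a clean row together with the maximal run of unclean rows which follows it.

Let $T$ be the number of rows of a piece and $\xi$ its displacement in $y$. Let $\mathsf n$ be its contribution to $\|G\|-L$, plus the diameters of its rectangles. Pieces can be concatenated freely, and their weights multiply.

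Let $\omega_0$ be the weight of a single clean row. A piece with $\mathsf n\ge1$ has diameter at most $C\mathsf n$ and weight at most $\omega_0^Te^{-c\beta\mathsf n}$, and there are at most $C^{\mathsf n}$ such pieces. To bound the holes we used Lemma A.2, together with $f^0_h-\theta_h\ge f_\infty-CL^{-100}$.

Call a piece *long* if $\mathsf n>w$. Replace the weight of a long piece by the larger quantity $\omega_0^Te^{-c\beta\mathsf n/2}$. Then choose $\omega_*\ge\omega_0$ so that
$$\mathsf p=\text{weight}\cdot\omega_*^{-T}$$
is a probability law. This law defines the free step.

It has uniform exponential tails and is aperiodic. By reflection in $t$, $\xi$ is symmetric. As $L\to\infty$, uniformly in $i$, it converges piece by piece to the law built without floor and ceiling. We define $\mathsf v=\mathbf E\xi^2/\mathbf ET>0$ for that limit.

Let $S(t)$ and $S'(t)$ be the positions of $G_1$ and $G_2$ in the last clean row up to $t$, measured inwards from the boundaries of $\mathcal S$. Let $\mathcal G'$ be the family of the other large contours outside the holes of $G_1,G_2$. An interval is *tidy* if:

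- the conclusions of Section C.2 hold;
- no long piece and no member of $\mathcal G'$ comes within distance $Cw$ of its rows;
- the defects of Lemma A.3 are sparse over it.

The stated properties of tidy intervals are then immediate.

### C.4. The law of the two steps.

Let $U(y)$ be the sum of $|f_i-f_{i-1}|$ over the columns of a row between the boundary of $\mathcal S$ and the position $y$. By (A.4) and Proposition B.1,
$$0.9a_i|y|\le U(y)\le1.1a_i|y|.$$

Suppose that $\mathcal G'$ is empty and that no piece is long. By (A.5), the weight of the two sequences of pieces is
$$\omega_*^{2L}\prod_{\text{pieces}}\mathsf p\cdot\exp\Big(-\sum_t\big[U(S(t))+U(S'(t))+\tilde O(1)a_i\big]\Big).\tag{C.2}$$
The error comes from the fields, and from replacing $f_{h_*}$ by $f_\infty$ on the hulls. Apart from a negligible interaction between $G_1$ and $G_2$, it is a sum of local terms. Since $a_iB_i=1/\ell_i$, it amounts to $o(1)$ per $B_i$ rows.

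In general, (C.2) is an upper bound after two changes. We omit the rows which meet $\mathcal G'$ or a long piece. We also multiply by $(Cx)^{\|\mathcal G'\|}\exp(-\sum\theta_{h(u)})$. Indeed, an omitted row gains at most $e^{o(1)}$, and this is absorbed by the contour or the long piece which it meets.

Cut each cyclic sequence at a clean row, and drop the condition that it closes up. This costs a power of $L$ and leaves two independent free steps. By Lemma A.2, the partition function is therefore at most $\omega_*^{2L}2^{L/B_i}$.

**Proof of (a).** Restrict to configurations with $\mathcal G'$ empty, with no long pieces, and with $3\ell_i\le S,S'\le4\ell_i$. Apply Donsker's theorem on successive intervals of length $B_i$, and the local limit theorem to close the loops. These configurations have weight at least $\omega_*^{2L}C^{-L/B_i}$. Together with Lemma A.3, this gives (a). It also bounds the partition function from below.

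**Proof of (b).** Assign to each interval a reason: it has non-sparse defects, it is near $\mathcal G'$, it is near a long piece, or it is tidy and $F_b$ occurs.

The first reason costs $L^{-100}$ per interval, by Lemma A.3. So does the second, by Lemma A.2, because the outermost members of $\mathcal G'$ have exterior label $i-1$ or $i$. For free steps, the third costs $L^{-100}$ per interval, by the exponential tails.

Separate the third reason from the fourth by Cauchy–Schwarz. Then apply the renewal property at the start of each interval with the fourth reason. This gives a factor $\sqrt q$ for each of them. The intervals which contain a cut may be ignored, at the price of a power of $L$. Summing over the reasons and dividing by the partition function proves (b).

**Proof of (c).** Apply (b) and Lemma 3.1 with three choices of $F_b$: the empty set, the event that $|S|$ is large, and the event that $S$ has a large modulus of continuity. This gives tidiness and tightness.

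Next fix $u<v$. Condition on all contours, except for the pieces of $G_1$ between the first clean row after $uB_k$ and the last clean row before $vB_k$. Outside an event of vanishing probability, (C.2) shows that these pieces form a free step conditioned on its total displacement and weighted by $\exp(-\sum_tU(S(t))+o(1))$. By Donsker's theorem and the local limit theorem, the conditioned free step converges to a Brownian bridge.

There is no field in $\{0<y\le B_{i+1}\}$. So, by (A.4) and Proposition B.1,
$$B_kU(\ell_ky)\to\lambda^{j-1}y\qquad\text{for }y\ge0,$$
locally uniformly. The functions $B_kU(\ell_k\,\cdot)$ are uniformly Lipschitz, so they converge on all of $\mathbb R$ along a subsequence. This proves (c). ∎

## References

[1] J. van den Berg, A uniqueness condition for Gibbs measures, with application to the 2-dimensional Ising antiferromagnet, *Comm. Math. Phys.* 152 (1993).

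[2] J. Bricmont, J. Fröhlich, Statistical mechanical methods in particle structure analysis of lattice field theories II, *Comm. Math. Phys.* 98 (1985).

[3] P. Caddeo, Y. H. Kim, E. Lubetzky, On level line fluctuations of SOS surfaces above a wall, arXiv:2309.09106.

[4] P. Caputo, S. Ganguly, Uniqueness, mixing, and optimal tails for Brownian line ensembles with geometric area tilt, arXiv:2305.18280.

[5] P. Caputo, D. Ioffe, V. Wachtel, Confinement of Brownian polymers under geometric area tilts, arXiv:1809.03209.

[6] P. Caputo, D. Ioffe, V. Wachtel, Tightness and line ensembles for Brownian polymers under geometric area tilts, in *Statistical Mechanics of Classical and Disordered Systems*, Springer (2019).

[7] P. Caputo, E. Lubetzky, F. Martinelli, A. Sly, F. L. Toninelli, Scaling limit and cube-root fluctuations in SOS surfaces above a wall, arXiv:1302.6941.

[8] J. Chen, R. Gheissari, E. Lubetzky, Logarithmic delocalization of low temperature 3D Ising and Potts interfaces above a hard floor, arXiv:2409.06079.

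[9] J. Chen, M. Hegde, Y. H. Kim, C. Serio, The 1:2:3 scaling relation for SOS level lines, arXiv:2612.07964.

[10] J. Chen, E. Lubetzky, The limiting law of the Discrete Gaussian level lines, arXiv:2509.04333.

[11] R. L. Dobrushin, Gibbs state describing coexistence of phases for a three-dimensional Ising model, *Theory Probab. Appl.* 17 (1972).

[12] R. Dobrushin, R. Kotecký, S. Shlosman, *Wulff Construction: A Global Shape from Local Interaction*, AMS (1992).

[13] S. Friedli, Y. Velenik, *Statistical Mechanics of Lattice Systems*, Cambridge University Press (2017).

[14] R. Gheissari, E. Lubetzky, Entropic repulsion of 3D Ising interfaces conditioned to stay above a floor, arXiv:2112.05133.

[15] M. Hegde, Y. H. Kim, C. Serio, Scaling limit and tail bounds for a random walk model of SOS level lines, arXiv:2502.10384.

[16] P. Holický, R. Kotecký, M. Zahradník, Rigid interfaces for lattice models at low temperatures, *J. Stat. Phys.* 50 (1988).

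[17] D. Ioffe, S. Ott, S. Shlosman, Y. Velenik, Critical prewetting in the 2D Ising model, *Ann. Probab.* 50 (2022).

[18] D. Ioffe, S. Shlosman, F. L. Toninelli, Interaction versus entropic repulsion for low temperature Ising polymers, arXiv:1407.3592.

[19] R. Kotecký, D. Preiss, Cluster expansion for abstract polymer models, *Comm. Math. Phys.* 103 (1986).

[20] S. Miracle-Solé, Surface tension, step free energy, and facets in the equilibrium crystal, *J. Stat. Phys.* 79 (1995).

[21] S. Sheffield, *Random Surfaces*, Astérisque 304 (2005).

[22] M. Zahradník, An alternate version of Pirogov–Sinai theory, *Comm. Math. Phys.* 93 (1984).
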